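\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Smoothing almost isometric actions of finite groups\\ by averaging at every scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of Grillet's theorem that a finite cyclic group of $(1+\frac1{4000})$-bilipschitz homeomorphisms of a closed 3-manifold is conjugate to a group of diffeomorphisms. The proof uses no 3-manifold topology. It applies to every finite group and every dimension $n$, with the constant $1+\frac1{1000n}$.
\end{abstract}

\section{Introduction}

Smith \cite{Sm} showed that the fixed set of a periodic homeomorphism of $S^3$ is a sphere, if it is not empty. This sphere may be wildly embedded, as in the involutions of Bing \cite{Bi} and of Montgomery and Zippin \cite{MZ}, and then no change of coordinates makes the map smooth. It is natural to ask how much regularity rules this out.

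Freedman and Starbird \cite{FS} proved that no conjugate of Bing's involution is Lipschitz, and we refer to \cite[Section 8]{DPT} for a survey of the quasiconformal problem. For general actions, Grillet \cite{Gr} proved that a finite cyclic group acting on a closed Riemannian 3-manifold by $(1+\frac1{4000})$-bilipschitz homeomorphisms can be conjugated to a smooth action. We give a simpler proof, which yields a stronger statement.

\begin{theorem}\label{main}
Let $M$ be a closed Riemannian $n$-manifold and let $\varepsilon=\dfrac1{1000n}$. If a finite group acts on $M$ by $(1+\varepsilon)$-bilipschitz homeomorphisms, then some homeomorphism of $M$ conjugates this action to a smooth action.
\end{theorem}

For $n=3$ we have $\varepsilon=\frac1{3000}$, so Grillet's theorem is a special case.

\begin{corollary}
Every action of a finite group, cyclic or not, by $(1+\frac1{4000})$-bilipschitz homeomorphisms of a closed Riemannian 3-manifold is conjugate to a smooth action.
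\end{corollary}

The proof in \cite{Gr}, the only earlier one that we know, goes through the fixed sets. They are manifolds by Smith theory. A flow gives them mapping cylinder neighborhoods, which are turned into tubular neighborhoods by separate arguments for surfaces and for curves, the first relying on Moore's theorem on cell-like maps. A theorem of Kwasik and Lee \cite{KL} then smooths the action.

We do not look at fixed sets at all, and we construct the conjugacy directly. In Euclidean notation, let $g_t$ be the mollification at scale $t$ of an element $g$ of the group $G$, and let
\[T_t\psi=\frac1{|G|}\sum_{g\in G}(g^{-1})_t\circ\psi\circ g .\]
The conjugacy is the limit of $T_{t/2}T_{t/4}\cdots T_{t/2^k}(\mathrm{id})$ as $k\to\infty$. It turns the action into a $C^1$ action, and such actions are classically known to be smoothable.

It is convenient to view $T_t$ as a map $P_t$ acting on approximate orbits. In Section \ref{secproof} we list four properties of these maps, under the name of a \emph{smoothing family}, and we reduce Theorem \ref{main} to two propositions. The first one is proved in Section \ref{seccriterion}, by comparing geometric sequences.

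\begin{restatable}{proposition}{criterion}\label{criterion}
If an action of a finite group on a closed Riemannian manifold has a smoothing family, then it is conjugate to a $C^1$ action.
\end{restatable}

The second one is proved in Section \ref{seclipschitz}. It rests on the fact that an almost isometric map of a Euclidean ball is close to a linear map.

\begin{restatable}{proposition}{existence}\label{existence}
For $\varepsilon=\frac1{1000n}$, every action of a finite group by $(1+\varepsilon)$-bilipschitz homeomorphisms of a closed Riemannian $n$-manifold has a smoothing family.
\end{restatable}

\begin{remark}
The smallness of $\varepsilon$ is essential to the method, which says nothing about actions with a large bilipschitz constant.
\end{remark}

\subsection{Sources of the ideas}

Averaging over orbits is also the starting point of \cite{Gr}, but no result of that paper is used here. The operator $T_t$ is a mollified form of the averaging of Bochner \cite{Bo} and of Grove and Karcher \cite{GK}. For mollification on manifolds, see Karcher \cite{Ka}. The closest result for maps that are already smooth is Weinstein's theorem on almost invariant submanifolds \cite{We}, which corrects almost actions of finite groups at a single scale. The idea of composing approximate projections over all dyadic scales is due to Reifenberg \cite{Re}, and equivariant Reifenberg charts appear under Ricci curvature bounds in \cite[Section 6]{Wa}. Lemma \ref{chain} is a cone condition of the kind used for invariant manifolds \cite{HPS}. Step 1 of Lemma \ref{flat} is an elementary case of John's rigidity theorem \cite{Jo}.

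\section{Proof of Theorem \ref{main}}\label{secproof}

Throughout the paper, $G$ is a finite group with identity element $e$, acting by homeomorphisms on a closed Riemannian manifold $M$.

\subsection{$C^1$ actions}

Beyond textbook facts, the only result that we quote is the following.

\begin{theorem}[Palais \cite{Pa}]\label{palais}
A $C^1$ action of a compact Lie group, in particular of a finite group, on a closed smooth manifold is conjugate to a $C^\infty$ action by a $C^1$ diffeomorphism.
\end{theorem}

This theorem plays no part in excluding wildness, since a $C^1$ action of a finite group is already locally linear \cite{Bo}.

\subsection{Smoothing families}

Let $X=\prod_{g\in G}M$. We write $y_g$ and $v_g$ for the components of a point $y$ and of a tangent vector $v$ of $X$, and we set
\[d(y,z)=\max_g d(y_g,z_g),\qquad \|v\|=\max_g|v_g|.\]
The group $G$ acts smoothly on $X$ by $(a\cdot y)_g=y_{ga}$. For $x\in M$ and $t>0$, consider the compact sets of approximate orbits
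\[B_t(x)=\{y\in X \mid d(y_g,gx)\le t\text{ for all }g\},\qquad U_t=\bigcup_{x\in M}B_t(x).\]
Note that $a\cdot B_t(x)=B_t(ax)$.

A \emph{smoothing family} consists, for all small $t>0$, of a smooth map $s_t:M\to X$ and a smooth equivariant map $P_t$ from an invariant neighborhood of $U_t$ to $X$, with the following properties.
\begin{itemize}
\item[(S1)] For all $x\in M$, we have $s_t(x)\in B_t(x)$ and $P_t(B_t(x))\subset B_{2t}(x)$.
\item[(S2)] If $v$ is based in $U_t$, then $\|DP_tv\|\le\frac65\|v\|$.
\item[(S3)] If $v$ is based in $U_t$ and $v'=DP_tv$ satisfies $\|v'\|\ge\frac12\|v\|$, then
\[|(DP_{2t}v')_e|\ge\tfrac23\|v'\|.\]
\item[(S4)] If $w\in TM$ and $v=Ds_tw$, then $\|v\|\ge\frac12|w|$ and $\|DP_tv\|\ge\frac12\|v\|$.
\end{itemize}
One should think of $P_t$ as a projection onto the set of orbits seen at scale $t$. Property (S3) says that a vector which is not much shortened by one projection is not much shortened by the next.

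\subsection{Reducing Theorem \ref{main} to two propositions}

\begin{proof}[Proof of Theorem \ref{main}]
The action has a smoothing family by Proposition \ref{existence}. It is therefore conjugate to a $C^1$ action by Proposition \ref{criterion}, and to a smooth action by Theorem \ref{palais}.
\end{proof}

\section{The smoothing criterion}\label{seccriterion}

The goal of this section is the following statement.

\criterion*

Fix $t_0$ smaller than the injectivity radius of $M$, and such that (S1)--(S4) hold for $t\le t_0$. In this section, an integer index $k$ stands for the scale $t_k=2^{-k}t_0$, so that $P_k$ maps $B_k(x)$ into $B_{k-1}(x)$. For $0\le j\le k$, define
\[F_{j,k}=P_{j+1}\circ\dots\circ P_k\circ s_k:M\to U_j ,\]
and let $f_k:M\to M$ be the $e$-component of $F_{0,k}$.

\subsection{The conjugating homeomorphism}

\begin{lemma}\label{limit}
For each $j$, there is a continuous equivariant map $\Psi_j:M\to U_j$ such that $d(F_{j,k}(x),\Psi_j(x))\le2t_0(3/5)^k$ for all $x\in M$ and $k\ge j$.
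\end{lemma}

\begin{proof}
By (S1), the compact sets $P_{j+1}\circ\dots\circ P_k(B_k(x))$ decrease with $k$. Every point of $B_k(x)$ is joined to the center $(gx)_g$ by a path in $B_k(x)$ of length at most $t_k$. By (S2), the $k$-th set thus has diameter at most $2t_k(6/5)^k=2t_0(3/5)^k$. Let $\Psi_j(x)$ be the unique point common to all these sets. The $k$-th set contains $F_{j,k}(x)$, which gives the estimate and hence the continuity of $\Psi_j$. Equivariance follows from that of the maps $P_k$ and from $a\cdot B_k(x)=B_k(ax)$.
\end{proof}

Let $\psi=\lim f_k$ be the $e$-component of $\Psi_0$. By equivariance,
\begin{equation}\label{components}
\Psi_0(x)_g=(g\cdot\Psi_0(x))_e=\psi(gx).
\end{equation}

To study $\psi$, we follow tangent vectors through the scales. A \emph{chain} is a finite or infinite sequence $v_0,v_1,\dots$ of tangent vectors of $X$, with $v_j$ based in $U_j$ and $v_{j-1}=DP_jv_j$.

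\begin{lemma}\label{chain}
If a chain satisfies $\|v_{k-1}\|\ge\frac12\|v_k\|$ for some $k\ge2$, then
\[\|v_j\|\le(3/2)^j\,|(v_0)_e|\qquad\text{for }1\le j<k.\]
\end{lemma}

\begin{proof}
By (S3), we have $|(v_{k-2})_e|\ge\frac23\|v_{k-1}\|$, and in particular $\|v_{k-2}\|\ge\frac12\|v_{k-1}\|$. By descending induction, $|(v_{j-1})_e|\ge\frac23\|v_j\|$ for all $1\le j<k$. Multiplying these inequalities gives the result.
\end{proof}

\begin{lemma}\label{homeo}
For $k\ge2$, the map $f_k$ is a diffeomorphism. The map $\psi$ is a homeomorphism.
\end{lemma}

\begin{proof}
For $w\in TM$, the vectors $v_j=DF_{j,k}w$ form a chain with $(v_0)_e=Df_kw$. By (S4), Lemma \ref{chain} applies to this chain, and
\[|w|\le2\|v_k\|\le4\|v_{k-1}\|\le4(3/2)^k\,|Df_kw|.\]
So $f_k$ is a local diffeomorphism of a closed manifold, hence a covering. It moves points by at most $t_0$, so it is homotopic to the identity. It is therefore a diffeomorphism, and its inverse is $4(3/2)^k$-Lipschitz.

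If $\psi(x)=\psi(x')$, then $d(f_k(x),f_k(x'))\le4t_0(3/5)^k$ by Lemma \ref{limit}. Hence $d(x,x')\le16t_0(9/10)^k$ for all $k\ge2$, and $x=x'$. As a uniform limit of surjections of a compact space, $\psi$ is also onto. It is thus a homeomorphism.
\end{proof}

\subsection{Differentiability of the conjugated action}

\begin{proof}[Proof of Proposition \ref{criterion}]
By (\ref{components}), the components of $\Psi_0\circ\psi^{-1}$ are the maps $\psi g\psi^{-1}$, so we must show that $\Psi_0\circ\psi^{-1}$ is $C^1$. It is the uniform limit of the smooth maps $\Phi_k=F_{0,k}\circ f_k^{-1}$. Embedding $X$ in a Euclidean space, it is enough to show that the derivatives $D\Phi_k$ are uniformly Cauchy on the unit tangent bundle of $M$.

Suppose that they are not. Then there are integers $k_i,l_i\to\infty$ and unit vectors $w_i$, converging to some $w\in T_zM$, such that $D\Phi_{k_i}w_i$ and $D\Phi_{l_i}w_i$ stay a definite distance apart. Consider the chain
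\[v^i_j=DF_{j,k_i}\big(Df_{k_i}^{-1}w_i\big),\qquad 0\le j\le k_i.\]
It starts at $v_0^i=D\Phi_{k_i}w_i$, whose $e$-component is $w_i$. By (S4) and Lemma \ref{chain}, we have $\|v^i_j\|\le(3/2)^j$ for $1\le j<k_i$. Along a diagonal subsequence, these chains converge to an infinite chain $(v_j)$ such that
\[v_j\text{ is based at }\Psi_j(\psi^{-1}z),\qquad (v_0)_e=w,\qquad\|v_j\|\le(3/2)^j\ \text{ for }j\ge1.\]
Along a further subsequence, the integers $l_i$ give a second chain $(v'_j)$ with the same three properties, and $v_0'\ne v_0$.

The difference $u_j=v_j-v'_j$ is a chain with $(u_0)_e=0$. Moreover $u_1\ne0$, because $u_0\ne0$. The conclusion of Lemma \ref{chain} thus fails for $j=1$, so its hypothesis fails for every $k\ge2$. This means that $\|u_k\|\ge2^{k-1}\|u_1\|$ for all $k\ge 2$, which contradicts $\|u_k\|\le2(3/2)^k$.
\end{proof}

\section{Finite $(1+\varepsilon)$-bilipschitz actions}\label{seclipschitz}

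It remains to construct smoothing families.

\existence*

\subsection{Mollifying and averaging}

Fix a smooth nonincreasing function $\theta:[0,\infty)\to[0,\infty)$, constant on $[0,\frac{10}{11}]$ and zero on $[1,\infty)$, such that $\chi(u)=\theta(|u|)$ has integral $1$ on $\R^n$. Embed $M$ smoothly in some $\R^N$, not necessarily isometrically, and let $\rho$ be a smooth retraction of a neighborhood of $M$ onto $M$. For $g\in G$ and small $t$, define
\[g_t(x)=\rho\left(\frac{\int_M\theta\big(d(x,z)/t\big)\,gz\;\mathrm dz}{\int_M\theta\big(d(x,z)/t\big)\,\mathrm dz}\right),\]
and set
\[s_t(x)_g=g_t(x),\qquad P_t(y)_g=\rho\Big(\frac1{|G|}\sum_{h\in G}(gh^{-1})_t(y_h)\Big).\]
For $y\in B_t(x)$ and $t$ small, all terms of the sum are close to $gx$, so $P_t$ is defined near $U_t$. These maps are smooth. Reindexing the sum by $h'=ha$ gives $P_t(a\cdot y)_g=P_t(y)_{ga}$, so $P_t$ is equivariant.

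The next lemma says that, in suitable frames, $DP_t$ nearly replaces each component of a vector by the mean of all its components.

\begin{lemma}\label{frames}
For all small $t$, property (S1) holds, and so does the following for every $x\in M$. For each $g\in G$, there is a trivialization $A_g$ of $TM$ over the closed ball of center $gx$ and radius $4t$, with values in $\R^n$, such that $0.99|w|\le|A_gw|\le1.01|w|$ and
\begin{align}
|A_g(Ds_tw)_g-A_ew|&\le0.06\,|w| &&\text{for }w\in T_xM,\label{ds}\\
|A_g(DP_rv)_g-\bar v|&\le0.06\,\|v\| &&\text{for }r\in\{t,2t\}\text{ and }v\text{ based in }B_r(x),\label{dp}
\end{align}
where $\bar v=\frac1{|G|}\sum_hA_hv_h$.
\end{lemma}

We first deduce the proposition from this lemma.

\begin{proof}[Proof of Proposition \ref{existence}]
Inequality (\ref{dp}) gives $0.99\|DP_tv\|\le1.07\|v\|$, which implies (S2). For the other two properties, we use the following observation about a vector $v$ based in $B_r(x)$, with $r\in\{t,2t\}$.

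\smallskip
\emph{If all the $A_gv_g$ lie within $0.12\|v\|$ of a single vector, then $|(DP_rv)_e|\ge\frac23\|v\|$.}
\smallskip

\noindent Indeed, they then lie within $0.24\|v\|$ of their mean $\bar v$, and one of them has norm at least $0.99\|v\|$. So $|\bar v|\ge0.75\|v\|$, and (\ref{dp}) gives $1.01\,|(DP_rv)_e|\ge0.69\|v\|$.

In the situation of (S3), choose $x$ such that $v$ is based in $B_t(x)$. Then $v'$ is based in $B_{2t}(x)$. By (\ref{dp}), the vectors $A_gv'_g$ lie within $0.06\|v\|\le0.12\|v'\|$ of $\bar v$, so the observation applies to $v'$ with $r=2t$.

In the situation of (S4), inequality (\ref{ds}) gives $1.01\|v\|\ge0.93|w|$, so $\|v\|\ge\frac12|w|$. It then shows that the vectors $A_gv_g$ lie within $0.12\|v\|$ of $A_ew$, so the observation applies to $v$ with $r=t$.
\end{proof}

\subsection{The estimate in a flat setting}

Let $\eta=2.1\,\varepsilon=0.0021/n$ and $\chi_\lambda(u)=\lambda^{-n}\chi(u/\lambda)$. In this subsection, balls are closed and centered at the origin of $\R^n$.

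\begin{lemma}\label{flat}
Let $\varphi_{g,h}$, for $g,h\in G$, be maps from the ball of radius $5$ to $\R^n$ which fix $0$ and satisfy
\begin{equation}\label{bilip}
\big|\,|\varphi_{g,h}(u)-\varphi_{g,h}(u')|^2-|u-u'|^2\,\big|\le\eta\,|u-u'|^2 .
\end{equation}
Suppose that $\varphi_{g,e}\circ\varphi_{e,h}=\varphi_{g,h}$ and $\varphi_{h,h}=\mathrm{id}$ on the ball of radius $4$. Then there are matrices $A_g$, with singular values in $[0.996,1.004]$, such that for $\lambda\in\{1,2\}$ and all $g,h$, the map
\[u\mapsto A_g(\chi_\lambda*\varphi_{g,h})(u)-A_hu\]
and its derivative have norm at most $0.058$ on the ball of radius $\lambda$.
\end{lemma}

\begin{proof}
\underline{Step 1:} We choose $A_g$ to be an approximate inverse of $\varphi=\varphi_{g,e}$.

Let $R=4.1$. For $|u|,|u'|\le R$, polarization and (\ref{bilip}) give
\[|\langle\varphi(u),\varphi(u')\rangle-\langle u,u'\rangle|\le\tfrac\eta2\big(|u|^2+|u'|^2+|u-u'|^2\big)\le3\eta R^2.\]
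Let $A_g$ be the matrix with rows $\varphi(Rb_i)/R$, where $(b_i)$ is the standard basis. The entries of $A_gA_g^T-I$ are at most $3\eta$ in absolute value, so its norm is at most $3n\eta=0.0063$. This gives the bound on the singular values. Likewise, each coordinate of $A_g\varphi(u)-u$ is at most $3\eta R$ in absolute value, so
\[|A_g\varphi_{g,e}(u)-u|\le3\sqrt n\,\eta R\le0.026/\sqrt n\qquad\text{for }|u|\le R.\]

\underline{Step 2:} We bound $E(u)=A_g\varphi_{g,h}(u)-A_hu$ for $|u|\le4$.

The point $u'=\varphi_{e,h}(u)$ satisfies $|u'|\le R$, and we have $\varphi_{g,h}(u)=\varphi_{g,e}(u')$ and $u=\varphi_{h,e}(u')$. Applying Step 1 to $g$ and to $h$ at the point $u'$, we get $|E(u)|\le0.052/\sqrt n$.

\underline{Step 3:} We mollify.

Convolution with the even kernel $\chi_\lambda$ preserves linear maps, so the map in the statement is $\chi_\lambda*E$. On the ball of radius $\lambda$, it only involves values of $E$ on the ball of radius $2\lambda\le4$. It is therefore bounded by $0.052$.

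For a unit vector $b$, the mean of $|\langle b,\cdot\rangle|$ on the unit sphere is at most $1/\sqrt n$, by the Cauchy--Schwarz inequality. Since $1.1|u|\ge1$ wherever $\nabla\chi(u)\neq0$, we obtain
\[\int|\partial_b\chi|\le\frac1{\sqrt n}\int|\nabla\chi|\le-\frac{1.1}{\sqrt n}\int\langle u,\nabla\chi(u)\rangle\,\mathrm du=1.1\sqrt n .\]
The derivative $\partial_b(\chi_\lambda*E)=(\partial_b\chi_\lambda)*E$ is thus bounded by $1.1\times0.052<0.058$.
\end{proof}

\subsection{Reduction to the flat case}

\begin{proof}[Proof of Lemma \ref{frames}]
Below, $o(1)$ denotes a quantity which tends to $0$ with $t$. It does so uniformly in $x$ and in the chosen frames, because $M$ is compact.

For each $g\in G$, identify $T_{gx}M$ isometrically with $\R^n$, and use the chart $\kappa_g(u)=\exp_{gx}(tu)$ on the $g$-th factor of $X$. Measure all lengths in $M$ in units of $t$, which only rescales the required trivializations. Then $B_{\lambda t}(x)$ is the product of the Euclidean balls of radius $\lambda$. On bounded sets, the metric converges smoothly to the Euclidean one as $t\to0$. Since $(1+\varepsilon)^{\pm2}$ lies strictly between $1-\eta$ and $1+\eta$, the maps
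\[\varphi_{g,h}=\kappa_g^{-1}\circ gh^{-1}\circ\kappa_h\]
satisfy the hypotheses of Lemma \ref{flat} for small $t$. We let the resulting matrix $A_g$ act on tangent vectors through the chart $\kappa_g$.

We claim that, in these charts and for $\lambda\in\{1,2\}$,
\begin{equation}\label{model}
\begin{aligned}
s_t(u)_g&=(\chi_1*\varphi_{g,e})(u)+o(1),\\
P_{\lambda t}(y)_g&=\frac1{|G|}\sum_h(\chi_\lambda*\varphi_{g,h})(y_h)+o(1),
\end{aligned}
\end{equation}
in the $C^1$ norm, for $|u|\le1$ and $|y_h|\le\lambda$. To see this, rescale $\R^N$ by $z\mapsto(z-gx)/t$, which commutes with taking means. By Taylor's formula, up to $C^1$ errors $o(1)$ on bounded sets, the inclusion of $M$ becomes a linear map $J:\R^n\to\R^N$, and $\rho$ becomes a linear left inverse of $J$. In the same sense, the normalized kernel defining $(gh^{-1})_{\lambda t}$ becomes $\chi_\lambda(u-u')\,\mathrm du'$. Substituting in the definitions gives (\ref{model}). No derivative of $\varphi_{g,h}$ is involved: this map only appears in a bounded integrand, and differentiation falls on the kernel.

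By Lemma \ref{flat} and (\ref{model}), for $y\in B_t(x)$ we have
\[|s_t(0)_g|\le\frac{0.058}{0.996}+o(1)<1,\qquad|P_t(y)_g|\le\frac{1.004+0.058}{0.996}+o(1)<2,\]
which is (S1). Differentiating (\ref{model}) and using Lemma \ref{flat} again, we obtain (\ref{ds}) and (\ref{dp}) with the constant $0.058+o(1)$. Finally, for $w\ne0$, the ratio $|A_gw|/|w|$ lies between $0.996-o(1)$ and $1.004+o(1)$. For small $t$, these are the required bounds.
\end{proof}

\begin{thebibliography}{HPS77}

\bibitem[Bin52]{Bi} R. H. Bing, \emph{A homeomorphism between the 3-sphere and the sum of two solid horned spheres}, Ann. of Math. 56 (1952), 354--362.

\bibitem[Boc45]{Bo} S. Bochner, \emph{Compact groups of differentiable transformations}, Ann. of Math. 46 (1945), 372--381.

\bibitem[DPT25]{DPT} G. C. David, P. Pankka and J. T. Tyson, \emph{The Heinonen--Semmes problems after thirty years}, arXiv:2510.19179.

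\bibitem[FS22]{FS} M. Freedman and M. Starbird, \emph{The geometry of the Bing involution}, arXiv:2209.07597.

\bibitem[GK73]{GK} K. Grove and H. Karcher, \emph{How to conjugate $C^1$-close group actions}, Math. Z. 132 (1973), 11--20.

\bibitem[Gri22]{Gr} L. Grillet, \emph{Smoothing finite-order bilipschitz homeomorphisms of 3-manifolds}, arXiv:2202.07294.

\bibitem[HPS77]{HPS} M. W. Hirsch, C. C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[Joh61]{Jo} F. John, \emph{Rotation and strain}, Comm. Pure Appl. Math. 14 (1961), 391--413.

\bibitem[Kar77]{Ka} H. Karcher, \emph{Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. 30 (1977), 509--541.

\bibitem[KL88]{KL} S. Kwasik and K. B. Lee, \emph{Locally linear actions on three-manifolds}, Math. Proc. Cambridge Philos. Soc. 104 (1988), 253--260.

\bibitem[MZ54]{MZ} D. Montgomery and L. Zippin, \emph{Examples of transformation groups}, Proc. Amer. Math. Soc. 5 (1954), 460--465.

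\bibitem[Pal70]{Pa} R. S. Palais, \emph{$C^1$ actions of compact Lie groups on compact manifolds are $C^1$-equivalent to $C^\infty$ actions}, Amer. J. Math. 92 (1970), 748--760.

\bibitem[Rei60]{Re} E. R. Reifenberg, \emph{Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type}, Acta Math. 104 (1960), 1--92.

\bibitem[Smi39]{Sm} P. A. Smith, \emph{Transformations of finite period. II}, Ann. of Math. 40 (1939), 690--711.

\bibitem[Wan26]{Wa} J. Wang, \emph{Fibrations and nilpotent collapsing structure}, arXiv:2611.23726.

\bibitem[Wei00]{We} A. Weinstein, \emph{Almost invariant submanifolds for compact group actions}, J. Eur. Math. Soc. 2 (2000), 53--86.

\end{thebibliography}

\end{document}
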